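\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem~\ref{diagonalThm}}
\newtheorem*{introB}{Theorem~\ref{mainThm}}
\newtheorem*{introC}{Corollary~\ref{hypersurfaceCor}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\Htr}{H_{\mathrm{tr}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\End}{End}
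\DeclareMathOperator{\Hom}{Hom}

\title{On Rational Maps of Small Degree from Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how small the degree of a non-birational, generically finite rational map from a very general complex hypersurface can be, when no condition is placed on the target. We prove that for hypersurfaces of degree $d$ the answer has order $d$, uniformly in the dimension. More precisely, the function field has no proper subfield of index less than $p$ whenever $p$ is a prime with $3p<d$. The same bound holds for hypersurface sections of any smooth projective variety. In particular, there are unirational fields with no proper subfield of index below any given bound.
\end{abstract}

\maketitle

\section*{Introduction}

For a complex variety $X$ of dimension $n\geq 1$, let $\mu(X)$ be the smallest degree greater than one of a dominant rational map $X\dashrightarrow Z$, where $Z$ runs over all varieties of dimension $n$. This is the smallest index of a proper subfield of $\C(X)$ containing $\C$. If $X\subset\P^{n+1}$ is a smooth hypersurface of degree $d\geq 3$, then projection from a point of $X$ shows that $\mu(X)\leq d-1$. Lower bounds are much harder to obtain. For hypersurfaces of general type they come from holomorphic forms. Bastianelli--De Poi--Ein--Lazarsfeld--Ullery showed that a very general hypersurface of degree $d\geq 2n+1$ has degree of irrationality $d-1$ \cite{BDELU17}. Lee--Pirola treated arbitrary targets for very general surfaces of degree at least five \cite{LP15}.

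Fano hypersurfaces have no holomorphic forms, and here one has relied on Koll\'ar's reduction to positive characteristic \cite{Kol95}. Chen--Stapleton used it to show that maps from a very general hypersurface to a \emph{ruled} variety have degree at least $\sqrt{n+2}/4$ when $d\geq n+1-\sqrt{n+2}/4$ \cite{CS20}; see also \cite{BY22}. Chen--Ji--Stapleton excluded \emph{Galois} maps when $d\geq 5\lceil (n+3)/6\rceil$ \cite{CJS22}. Neither theorem applies to a non-Galois triple cover of a non-ruled variety, and both require $d$ to grow linearly with $n$. In this paper we give a bound that holds for all targets and all monodromy groups and does not involve $n$.

For stable rationality, the dependence on the dimension was recently removed by Hotchkiss \cite{Hot26} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26}. In \cite{BBPZ26} a hypersurface is made singular along a nonlinear subvariety, and the normal directions become the variables of a diagonal form. We use a degeneration of this shape,
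\[
A_1G_1^p+\dots+A_cG_c^p+t^pB=0,
\]
where the $G_i$ are cubics and $c$ is about $n/2$. One component $Y$ of the limit is fibered in diagonal hypersurfaces of degree $p$ over the variety $D=\{G_1=\dots=G_c=0\}$, which is of general type. The forms on $D$ force a subfield of small index in $\C(Y)$ to contain $\C(D)$, and this leaves a problem about the generic fiber. Diagonal forms of higher degree with variable coefficients were used by Schreieder to bound torsion orders \cite{Sch21}. Gong--Liang--Xu also use a non-uniruled base in a special fiber to pass to a non-closed field \cite{GLX26}.

The problem on the generic fiber comes down to a statement about functions modulo $p$-th powers, which we illustrate in one variable. Let $f\colon\P^1\to\P^1$ have degree $k<p$, and suppose that $x$ and $1+x$ are both functions of $f$ up to $p$-th powers. Then the vectors $(\ord x,\ord(1+x))$ at two points of one fiber agree modulo $p$ up to a unit. At $0$, $-1$ and $\infty$ these vectors are $(1,0)$, $(0,1)$ and $(-1,-1)$, and elsewhere they vanish. So $f$ is totally ramified at three points, and the Riemann--Hurwitz formula gives $k=1$. In several variables we replace this count by the trace of a logarithmic volume form. This leads to the following theorem.

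\begin{introA}
Let $K$ be the function field of a complex variety, and let $t_1,\dots,t_c$, with $c\geq 2$, be part of a regular system of parameters at a smooth closed point. Let $p$ be a prime and $L$ the function field over $K$ of $1+t_1z_1^p+\dots+t_cz_c^p=0$.
\begin{enumerate}
\item If $K\subset M\subset L$ and $[L:M]<p$, then $M=L$.
\item No extension of $L$ of degree less than $p$ has the form $F(x)$, with $K\subset F$ and $x$ transcendental over $F$.
\end{enumerate}
\end{introA}

The degeneration can be carried out in any ambient variety, which gives our main result.

\begin{introB}
Let $W$ be a smooth complex projective variety of dimension at least two, and let $H$ be a very ample divisor on $W$. Let $p$ be a prime and $d>3p$. Then a very general $X\in|dH|$ satisfies $\mu(X)\geq p$.
\end{introB}

For hypersurfaces in projective space, this determines the order of growth of $\mu$.

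\begin{introC}
A very general hypersurface $X\subset\P^{n+1}$ of degree $d\geq 3$ and dimension $n\geq 1$ satisfies $d/6\leq\mu(X)\leq d-1$. Moreover, $\mu(X)\geq(1/3-o(1))d$ as $d\to\infty$, uniformly in $n$.
\end{introC}

For example, a very general hypersurface of degree at least $16$ has no rational map of degree $2$, $3$ or $4$ onto any variety, even in the dimensions where it is unirational. We do not determine the exact value of $\mu(X)$, and we do not expect the constant $1/3$ to be optimal.

Section~\ref{section1} collects the facts on valuations that we need and gives a criterion for bounding $\mu$ by degeneration. Section~\ref{section2} treats diagonal hypersurfaces. In Section~\ref{section3} we control the base $D$ by Hodge theory. In Section~\ref{section4} we construct the degeneration and prove the main theorem.

\subsection*{Notation}
Varieties are integral, and they are defined over $\C$ unless another field is named. All subfields contain the ground field, and all valuations are trivial on $\C$. A variety is \emph{ruled} if it is birational to a product with $\P^1$. The letter $p$ always denotes a prime. Hodge structures and singular cohomology have rational coefficients.

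\section{Subfields and degenerations}\label{section1}

\subsection{Subfields of Function Fields}

\begin{definition}
Let $X$ be a variety of positive dimension over an algebraically closed field $\Bbbk$ of characteristic $0$. We let $\mu(X)$ be the minimum of $[\Bbbk(X):M]$ over all fields $\Bbbk\subset M\subsetneq\Bbbk(X)$.
\end{definition}

This is a birational invariant. It is also unchanged when $X$ is transported along an isomorphism of ground fields.

\begin{example}
We have $\mu(X)=2$ exactly when $X$ has a birational involution, as every ruled variety does. If $X$ is not rational, then $\mu(X)$ is at most its degree of irrationality.
\end{example}

\subsection{Extensions of Valuations}

Let $M\subset L$ be a finite extension and $v$ a valuation of $M$. We regard the extensions of $v$ to $L$ as maps to $v(M^\times)\otimes\Q$. We use the following facts \cite[Chapter VI, \S\S 7, 11, 12]{ZS60}.
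\begin{itemize}
\item[(V1)] There are finitely many extensions. Since the residue characteristic is $0$, their ramification indices and residue degrees satisfy $\sum e_if_i=[L:M]$.
\item[(V2)] Let $\widetilde v$ be an extension of $v$ to a Galois closure $N$ of $L/M$. Every extension of $v$ to $L$ equals $\widetilde v\circ\sigma$ for some $M$-embedding $\sigma\colon L\to N$.
\end{itemize}

\begin{definition}
Elements $g_1,\dots,g_r\in M^\times$ are \emph{independent modulo $p$ at $v$} if their values are linearly independent in $v(M^\times)\otimes\Z/p$.
\end{definition}

This condition depends only on the classes of the $g_i$ modulo $p$-th powers.

\begin{lemma}\label{independenceLemma}
Let $g_1,\dots,g_r\in M^\times$.
\begin{enumerate}
\item Suppose that $[L:M]<p$, and let $w$ be any extension of $v$ to $L$. Then the $g_i$ are independent modulo $p$ at $v$ if and only if they are so at $w$.
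\item If the $g_i$ are independent modulo $p$ at $v$, then their values are linearly independent over $\Z$, and they are algebraically independent over $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the ramification index is less than $p$, so the inclusion of value groups is an isomorphism modulo $p$. In (2), the value group is torsion free, so a nontrivial relation among the values can be taken with coprime coefficients. It then remains nontrivial modulo $p$. Hence there is no such relation, and distinct monomials in the $g_i$ have distinct values.
\end{proof}

\begin{example}\label{monomialEx}
We call a valuation of $\C(x_1,\dots,x_m)$ \emph{monomial} if the values of the $x_j$ are linearly independent over $\Z$. These values then form a basis of the value group. Thus a valuation is monomial if and only if $x_1,\dots,x_m$ are independent modulo $p$ at it. The lexicographic order of vanishing is an example.
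\end{example}

\subsection{Semistable Degenerations}

We recall a theorem of Abhyankar \cite{Abh56}; see also \cite[Section VI.1]{Kol96}. Let $w$ be a discrete valuation of the function field of a smooth variety of dimension $n+1$, with residue field of transcendence degree $n$. If $w$ has a center of codimension at least two, then its residue field is the function field of a ruled variety. This theorem underlies the specialization of ruledness and of birational automorphisms (cf.\ \cite{Kol95,CJS22}). We apply it to subfields.

\begin{proposition}\label{degenerationProp}
Let $\X\to C$ be a projective morphism from a smooth variety to a smooth curve, whose geometric generic fiber $\X_{\overline\eta}$ is integral of dimension $n\geq 1$. Suppose that some fiber is the reduced union of two smooth varieties $X'$ and $Y$ meeting transversely, and that
\begin{enumerate}
\item $\mu(Y)\geq p$, and
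\item neither $X'$ nor any ruled variety of dimension $n$ has a dominant rational map to $Y$ of degree less than $p$.
\end{enumerate}
Then $\mu(\X_{\overline\eta})\geq p$.
\end{proposition}

\begin{proof}
Suppose that $\X_{\overline\eta}$ has a dominant rational map of degree $k$, with $1<k<p$. It is defined over the function field of a finite cover of $C$. Near the given fiber, base change to this cover creates at worst transversal singularities of type $A$ along $X'\cap Y$. These are resolved by inserting $\P^1$-bundles over $X'\cap Y$. We may therefore assume that $\X$ is smooth, that the special fiber is reduced and consists of $X'$, $Y$ and ruled varieties, and that there is a field $\C(C)\subset M\subset\C(\X)$ of index $k$.

Let $w=\ord_Y$. A local parameter of $C$ lies in $M$ and has value $1$, so $w$ has ramification index $1$ over $M$. Its residue degree is at most $k$, hence equal to $1$ by (1). So $w|_M$ has residue field $\C(Y)$, and by (V1) it has a second extension $w'\neq w$.

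The residue field of $w'$ is an extension of $\C(Y)$ of degree less than $p$, and in particular has transcendence degree $n$. By properness, $w'$ has a center on the special fiber. This center is either a component other than $Y$, or has codimension at least two in $\X$. The residue field of $w'$ is therefore the function field of $X'$ or of a ruled variety. This contradicts (2).
\end{proof}

\section{Diagonal hypersurfaces}\label{section2}

We first show that a subfield of small index which contains the coordinates of a torus up to $p$-th powers also carries its invariant volume form. We then apply this to the residue field of a distinguished valuation on a diagonal hypersurface.

\subsection{Descent of Logarithmic Forms}

For a finite extension $E\subset\kappa$ of function fields, we have $\Omega^m_\kappa=\Omega^m_E\otimes_E\kappa$, where differentials are taken over $\C$. We regard $\Omega^m_E$ as a subset of $\Omega^m_\kappa$.

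\begin{proposition}\label{volumeProp}
Let $\kappa=\C(x_1,\dots,x_m)$ with $m\geq 1$, and let $E\subset\kappa$ be a subfield of index $k<p$. Suppose that $x_j=s_jh_j^p$ for every $j$, with $s_j\in E$ and $h_j\in\kappa$. Then
\[
\omega=\dlog x_1\wedge\dots\wedge\dlog x_m
\]
belongs to $\Omega^m_E$.
\end{proposition}

\begin{proof}
Let $N$ be a Galois closure of $\kappa/E$, and consider the trace
\[
\theta=\sum_\sigma\sigma(\omega)\in\Omega^m_E\subset\Omega^m_\kappa,
\]
where $\sigma$ runs over the $E$-embeddings $\kappa\to N$. We show that $\theta$ is a nonzero constant multiple of $\omega$.

\emph{Step 1. If $\nu$ is a monomial valuation of $\kappa$, then every extension of $\nu|_E$ to $\kappa$ is monomial.} The $s_j$ are independent modulo $p$ at $\nu$. By Lemma~\ref{independenceLemma}, they are so at $\nu|_E$, and then at each of its extensions. The same therefore holds for the $x_j$, and we conclude by Example~\ref{monomialEx}.

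\emph{Step 2. We have $\theta=\lambda\omega$ for some $\lambda\in\C$.} Let $P\subset\P^m$ be a prime divisor, and let $\rho$ be an extension of $\ord_P$ to $N$. Each $\sigma(\omega)$ is a product of logarithmic differentials, so it has at most a simple pole at $\rho$. The order of a pole of a top degree form does not decrease under pullback to $N$. Hence $\theta$ has at most a simple pole along $P$.

Now assume that $P$ is not one of the $m+1$ coordinate hyperplanes, and suppose that some $\sigma(\omega)$ has a pole at $\rho$. Then the values $\rho(\sigma x_j)$ are not all zero. A change of the coordinates $x_j$ by an element of $\mathrm{GL}_m(\Z)$ preserves the hypotheses and changes $\omega$ by a sign. So we may assume that $\rho(\sigma x_1)>0$ and that $\rho(\sigma x_j)=0$ for $j\geq 2$. As $\sigma(\omega)$ has nonzero residue, the reductions of $\sigma x_2,\dots,\sigma x_m$ are algebraically independent. Thus $\rho\circ\sigma$ is a multiple of the $x_1$-adic valuation of $\kappa$.

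Composing $\rho\circ\sigma$ with a monomial valuation of its residue field $\C(x_2,\dots,x_m)$ gives a monomial valuation $\nu$ of $\kappa$. The restriction $\nu|_E$ is the composite of $\rho|_E=\ord_P|_E$ with a valuation of its residue field. Extend the latter to $\C(P)$ and compose with $\ord_P$. The result is an extension of $\nu|_E$ to $\kappa$, so it is monomial by Step 1. But the $x_j$ are units along $P$, so their restrictions to $P$ have linearly independent values and are algebraically independent. This is impossible, since $\dim P=m-1$.

It follows that $\theta$ has at most simple poles along the coordinate hyperplanes and no other poles. Such a form is a constant multiple of $\omega$.

\emph{Step 3. We have $\lambda\neq 0$.} Let $\nu$ be the lexicographic valuation of $\kappa$, and let $\widetilde\nu$ be an extension to $N$. Fix a basis of $\nu(E^\times)\simeq\Z^m$, and put
\[
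\delta_\sigma=\det\bigl(\widetilde\nu(\sigma x_1),\dots,\widetilde\nu(\sigma x_m)\bigr)\in\Q.
\]
The valuation $\widetilde\nu$ is a composite of $m$ discrete valuations. The corresponding iterated residue is $\C$-linear on the span of the forms $\dlog g_1\wedge\dots\wedge\dlog g_m$. It sends such a form to a fixed nonzero multiple of $\det(\widetilde\nu(g_1),\dots,\widetilde\nu(g_m))$. Applying it to $\theta=\lambda\omega$ gives
\[
\lambda\,\delta_{\mathrm{id}}=\sum_\sigma\delta_\sigma .
\]
By Step 1, each $\widetilde\nu\circ\sigma$ is monomial, so the vectors $\widetilde\nu(\sigma x_j)$ form a basis of its value group. Hence $\delta_\sigma=\pm1/e_\sigma$, where $e_\sigma<p$ is its ramification index over $E$. Moreover,
\[
\widetilde\nu(\sigma x_j)=\nu(s_j)+p\,\widetilde\nu(\sigma h_j),
\]
and the coordinates of $\widetilde\nu(\sigma h_j)$ lie in $e_\sigma^{-1}\Z$. So all the $\delta_\sigma$ are congruent modulo $p\Z_{(p)}$.

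Suppose that $\delta_\sigma$ and $\delta_\tau$ have opposite signs. Then $p$ divides $e_\sigma+e_\tau$. On the other hand, $\widetilde\nu\circ\sigma$ and $\widetilde\nu\circ\tau$ are distinct extensions of $\nu|_E$, so $e_\sigma+e_\tau\leq k<p$ by (V1). This is a contradiction. All the $\delta_\sigma$ therefore have the same sign, and $\lambda\neq0$.
\end{proof}

\begin{corollary}\label{hyperplaneCor}
Let $c\geq2$, and let $\kappa$ be the function field of the hyperplane $u_0+\dots+u_c=0$ in $\P^c$. Let $E\subset\kappa$ be a subfield of index less than $p$ such that $u_i/u_0\in E^\times\cdot(\kappa^\times)^p$ for every $i$. Then $E=\kappa$.
\end{corollary}

\begin{proof}
For each $i$, the $u_j$ with $j\neq i$ are homogeneous coordinates on the hyperplane. Let $\omega_i$ be the logarithmic volume form of the corresponding torus, which is defined up to sign. By Proposition~\ref{volumeProp}, every $\omega_i$ lies in the one-dimensional $E$-vector space $\Omega_E^{c-1}$.

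These coordinate systems differ by matrices of determinant $\pm1$. So there is a single generator $\Omega$ of $H^0(\P^{c-1},\Omega^{c-1}(c))$ with $\omega_i=\pm\Omega/\prod_{j\neq i}u_j$ for all $i$. Hence $u_i/u_0=\pm\omega_i/\omega_0\in E$.
\end{proof}

\subsection{The Gauss Valuation}

Let $K$ be the function field of a variety of dimension $q$, and let $t_1,\dots,t_q$ be a regular system of parameters at a smooth closed point. The lexicographic order of vanishing is a valuation $v$ of $K$ with residue field $\C$. Its value group $\Gamma$ has basis $v(t_1),\dots,v(t_q)$.

Fix $c$ with $2\leq c\leq q$, and let $L$ be the function field over $K$ of the hypersurface
\begin{equation}\label{diagonalEq}
1+t_1z_1^p+\dots+t_cz_c^p=0.
\end{equation}
Put $u_0=1$ and $u_i=t_iz_i^p$, so that $u_0+\dots+u_c=0$. The field $K(u_1,\dots,u_{c-1})$ is purely transcendental over $K$, and $L$ has degree at most $p^c$ over it. Its Gauss valuation is the unique extension of $v$ for which $u_1,\dots,u_{c-1}$ are units with algebraically independent reductions. The element $u_c$ is then also a unit.

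Any extension $w$ of the Gauss valuation to $L$ satisfies $w(z_i)=-v(t_i)/p$, so its ramification index is at least $p^c$. By (V1), the extension $w$ is unique,
\begin{equation}\label{indexEq}
[w(L^\times):\Gamma]=p^c,
\end{equation}
and its residue field $\kappa$ is the function field of the hyperplane $\overline u_0+\dots+\overline u_c=0$. Correspondences of small degree cannot move this valuation.

\begin{lemma}\label{rigidityLemma}
Let $L\subset L'$ be an extension of degree less than $p$, and let $w'$ be an extension of $w$ to $L'$. Then $w'\circ\sigma=w$ for every $K$-embedding $\sigma\colon L\to L'$.
\end{lemma}

\begin{proof}
We have $\sigma(u_j)=u_jh_j^p$, where $h_0=1$ and $h_j=\sigma(z_j)/z_j$ for $j\geq1$. Let $J\subset\{0,\dots,c\}$ be the set of indices at which $w'(h_j)$ is minimal, and choose $a\in J$. For $j\in J$, the reduction of $\sigma(u_j/u_a)$ in the residue field $\kappa'$ of $w'$ is
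\[
y_j=(\overline u_j/\overline u_a)\cdot\bigl(\overline{h_j/h_a}\bigr)^p.
\]
Reducing the relation $\sum_j\sigma(u_j/u_a)=0$ gives
\begin{equation}\label{relationEq}
1+\sum_{j\in J\setminus\{a\}}y_j=0.
\end{equation}

Let $I$ be a proper subset of $\{0,\dots,c\}$ with $a\in I\subset J$. The ratios $\overline u_j/\overline u_a$, for $j\in I\setminus\{a\}$, are part of a system of affine coordinates on the hyperplane. So they are independent modulo $p$ at some valuation of $\kappa$. Since $[\kappa':\kappa]<p$, Lemma~\ref{independenceLemma} shows that the corresponding $y_j$ are independent modulo $p$ at a valuation of $\kappa'$. They are therefore algebraically independent over $\C$.

By \eqref{relationEq} we cannot take $I=J$, so $J=\{0,\dots,c\}$. Now take $a=0$ and $I=\{0,\dots,c-1\}$. We find that $u_1,\dots,u_{c-1}$ are units for $w'\circ\sigma$ with algebraically independent reductions. Thus $w'\circ\sigma$ extends the Gauss valuation, and so it equals $w$.
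\end{proof}

\begin{theorem}\label{diagonalThm}
Let $K$ be the function field of a complex variety, and let $t_1,\dots,t_c$, with $c\geq 2$, be part of a regular system of parameters at a smooth closed point. Let $p$ be a prime and $L$ the function field over $K$ of $1+t_1z_1^p+\dots+t_cz_c^p=0$.
\begin{enumerate}
\item If $K\subset M\subset L$ and $[L:M]<p$, then $M=L$.
\item No extension of $L$ of degree less than $p$ has the form $F(x)$, with $K\subset F$ and $x$ transcendental over $F$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\sigma$ be an $M$-embedding of $L$ in a Galois closure of $L/M$. The compositum $L\cdot\sigma(L)$ has degree less than $p$ over $L$. So (V2) and Lemma~\ref{rigidityLemma} show that $w$ is the only extension of $w|_M$ to $L$. Its ramification index is less than $p$ and divides $p^c$ by \eqref{indexEq}, so it equals $1$. By (V1), the residue field $E$ of $w|_M$ satisfies $[\kappa:E]=[L:M]$.

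Since $w(M^\times)=w(L^\times)$, we can choose $b_i\in M$ with $w(b_i)=w(z_i)$. Then
\[
u_i=(t_ib_i^p)\cdot(z_i/b_i)^p,
\]
where both factors are units and the first lies in $M$. Hence $\overline u_i\in E^\times\cdot(\kappa^\times)^p$. Corollary~\ref{hyperplaneCor} gives $E=\kappa$, so $M=L$.

(2) Suppose that $F(x)$ is such an extension, and let $w'$ be an extension of $w$ to it. Let $g$ be the $F$-automorphism of $F(x)$ with $g(x)=t_1x$. By Lemma~\ref{rigidityLemma}, the valuation $w'\circ g^j$ extends $w$ for every $j\in\Z$. Its value at $x$ is $w'(x)+jv(t_1)$. So $w$ has infinitely many extensions, contradicting (V1).
\end{proof}

\begin{remark}
The bound in (1) is optimal, since $K(z_1,\dots,z_{c-1})$ has index $p$ in $L$.
\end{remark}

\section{Fibrations over complete intersections}\label{section3}

Theorem~\ref{diagonalThm} concerns subfields that contain $K$. We now show that this condition is automatic when $K$ is the function field of a sufficiently positive complete intersection. The argument combines the traces of holomorphic forms used in \cite{BDELU17} with the absence of Hodge endomorphisms, as in the work of Lazarsfeld--Martin on self-correspondences \cite{LM23}.

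\subsection{Vanishing Cohomology}

Let $W$ be a smooth projective variety of dimension $n+1\geq2$ with a very ample divisor $H$. Let $1\leq c\leq n$, and let $a_1,\dots,a_c$ be positive integers. Put
\[
q=n+1-c,\qquad r=a_1+\dots+a_c-n-2,
\]
and assume that $r\geq1$. Let $D$ be the intersection of very general members of $|a_1H|,\dots,|a_cH|$, and let $W^+$ be the intersection of the first $c-1$ of them. Thus $\dim D=q$. By the Lefschetz theorems,
\[
H^q(D)\simeq H^q(W)\oplus V,\qquad V=\ker\bigl(H^q(D)\to H^{q+2}(W^+)\bigr).
\]

\begin{lemma}\label{hodgeLemma}
The Hodge structure $V$ has the following properties.
\begin{enumerate}
\item Given at most $r+1$ distinct points of $D$, some form in $V^{q,0}$ is nonzero at the first and vanishes at the others. The ratios of forms in $V^{q,0}$ generate $\C(D)$.
\item In the category of Hodge structures, $\End(V)=\Q$ and $\Hom(V,H^q(W))=0$. In particular, $V$ is simple.
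\end{enumerate}
\end{lemma}

\begin{proof}
Sections of $K_W+(n+2)H+rH$ restrict to sections of $K_{W^+}+D$, and the residues of these lie in $V^{q,0}$. The divisor $K_W+(n+2)H$ is basepoint free by Kodaira vanishing and Castelnuovo--Mumford regularity. Multiplying its sections by products of $r$ hyperplane sections proves (1).

Now let $D$ vary in $W^+$. By \cite[Th\'eor\`eme 4.4.1]{Del80}, the monodromy group is Zariski dense in the symplectic or orthogonal group of $V$, unless $q$ is even and the group is finite. In the finite case, the theorem of the fixed part shows that the Picard--Lefschetz reflections are morphisms of Hodge structures. The vanishing cycles are then Hodge classes, which contradicts $V^{q,0}\neq0$. For even $q$ this also excludes $\dim V=2$, as the intersection form would be definite.

Hence every subgroup of finite index in the monodromy group acts absolutely irreducibly on $V$, and $\dim V\geq2$. It acts trivially on $H^q(W)$. For very general $D$, each Hodge endomorphism of $H^q(D)$ commutes with such a subgroup \cite[Proposition 7.5]{Del72}. This proves (2).
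\end{proof}

\subsection{Descent of the Base}

For a smooth projective variety $Y$, let $\Htr^q(Y)$ be the smallest Hodge substructure of $H^q(Y)$ whose complexification contains $H^{q,0}(Y)$. It is preserved by every Hodge endomorphism of $H^q(Y)$. If $\pi\colon Y\to D$ is a surjective morphism, then $\pi^*$ is injective. Since $V$ is simple and $V^{q,0}\neq0$, we have $\pi^*V\subset\Htr^q(Y)$.

\begin{proposition}\label{baseProp}
Let $\pi\colon Y\to D$ be a surjective morphism from a smooth projective variety, and suppose that every holomorphic $q$-form on $Y$ is pulled back from $D$. Then every subfield $M\subset\C(Y)$ of index $k\leq r+1$ contains $\C(D)$.
\end{proposition}

\begin{proof}
After blowing up $Y$, we may assume that $M\subset\C(Y)$ is induced by a morphism $\phi\colon Y\to Z$ of smooth projective varieties. The Hodge endomorphism $\phi^*\phi_*$ maps $\pi^*V$ into
\[
\Htr^q(Y)\subset\pi^*H^q(D)\simeq H^q(W)\oplus V.
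\]
By Lemma~\ref{hodgeLemma}, it acts on $\pi^*V$ as a scalar $\lambda$.

We claim that $\lambda\neq0$. Choose a small ball $U\subset Z$ over which $\phi$ is a trivial covering, with sections $s_1,\dots,s_k$, and put $g_i=\pi\circ s_i$. For a holomorphic $q$-form $\eta$ on $D$ we have
\[
(\phi_*\pi^*\eta)|_U=\sum_{i=1}^k g_i^*\eta .
\]
Choose $z\in U$ such that $g_1$ is a submersion at $z$, and such that $g_i(z)\neq g_1(z)$ whenever $g_i$ and $g_1$ are different maps. By Lemma~\ref{hodgeLemma}, there is a form $\eta\in V^{q,0}$ which is nonzero at $g_1(z)$ and vanishes at every $g_i(z)\neq g_1(z)$. At $z$, the sum is then a positive multiple of $g_1^*\eta$, so it is nonzero. This proves the claim.

It follows that $\pi^*\eta=\lambda^{-1}\phi^*\phi_*\pi^*\eta$ lies in $\Omega^q_M$ for every $\eta\in V^{q,0}$. Two nonzero elements of $\Omega^q_M$ that are proportional over $\C(Y)$ are proportional over $M$. So $M$ contains the ratios of the forms in $V^{q,0}$, and these generate $\C(D)$.
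\end{proof}

\begin{lemma}\label{dominationLemma}
Let $X'\to W$ be a morphism from a smooth projective variety, and suppose that every holomorphic $q$-form on $X'$ is pulled back from $W$. Then there is no dominant rational map $X'\dashrightarrow D$.
\end{lemma}

\begin{proof}
After blowing up $X'$, such a map embeds $V$ in $\Htr^q(X')$, which is contained in the image of $H^q(W)$. Polarizable Hodge structures are semisimple, so this contradicts $\Hom(V,H^q(W))=0$.
\end{proof}

\section{Applications}\label{section4}

\subsection{Hypersurface sections}

Let $W$ and $H$ be as in Section~\ref{section3}. Fix integers $d$ and $c$ with $d>3p$, $2\leq c\leq(n+1)/2$ and $3c>n+2$. Let $G_1,\dots,G_c\in H^0(W,3H)$ be very general, and let $D$ be their common zero locus. Its dimension $q=n+1-c$ satisfies $c\leq q<n$.

Let $t$ be the coordinate on $\A^1$, and let $\W$ be the blow-up of $W\times\A^1$ along $D\times\{0\}$. The fiber of $\W$ over $0$ is the transverse union of the blow-up $\widetilde W$ of $W$ along $D$ and the exceptional divisor $P$, which is a $\P^c$-bundle over $D$. For $A_i\in H^0(W,(d-3p)H)$ and $B\in H^0(W,dH)$, the section
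\begin{equation}\label{familyEq}
A_1G_1^p+\dots+A_cG_c^p+t^pB
\end{equation}
vanishes to order at least $p$ along $P$. It therefore defines a divisor $\X\in|dH-pP|$ on $\W$.

\begin{lemma}\label{familyLemma}
For general $A_1,\dots,A_c$ and $B$, the following hold.
\begin{enumerate}
\item The total space $\X$ is smooth. Its fiber over $0$ is the reduced transverse union of the smooth varieties $X'=\X\cap\widetilde W$ and $Y=\X\cap P$.
\item Every holomorphic $q$-form on $X'$ is pulled back from $W$, and every holomorphic $q$-form on $Y$ is pulled back from $D$.
\item The extension $\C(D)\subset\C(Y)$ is of the form $K\subset L$ in Theorem~\ref{diagonalThm}.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal of $D\times\{0\}$ is generated by $G_1,\dots,G_c$ and $t$. So the sections \eqref{familyEq} form a basepoint free linear subsystem of $|dH-pP|$. By Bertini's theorem, $\X$ is smooth and transverse to $\widetilde W$, $P$ and $\widetilde W\cap P$.

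The divisor $3H-P$ is basepoint free, and it is relatively ample over $W\times\A^1$. Hence
\[
dH-pP=p(3H-P)+(d-3p)H
\]
is ample on both $\widetilde W$ and $P$. It follows that $X'$ and $Y$ are connected, which proves (1). Since $q<n$, statement (2) follows from the Lefschetz hyperplane theorem.

Since $c\leq q$, the divisors $A_i=0$ on $D$ have a common point. By generality, we can choose one at which they meet transversely and $B$ is nonzero. Choose $h\in H^0(W,H)$ which is also nonzero there. Then the functions $t_i=A_ih^{3p}/B$ are part of a regular system of parameters of $D$ at this point. The functions $z_i=G_i/(th^3)$ restrict to affine coordinates on the generic fiber of $P\to D$. Dividing \eqref{familyEq} by $t^pB$ shows that the generic fiber of $Y\to D$ is given by \eqref{diagonalEq}.
\end{proof}

\begin{theorem}\label{mainThm}
Let $W$ be a smooth complex projective variety of dimension at least two, and let $H$ be a very ample divisor on $W$. Let $p$ be a prime and $d>3p$. Then a very general $X\in|dH|$ satisfies $\mu(X)\geq p$.
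\end{theorem}

\begin{proof}
We may assume that $p\geq3$. Write $\dim W=n+1$. Choose a countable algebraically closed field $\Bbbk_0\subset\C$ over which $W$ and $H$ are defined, and a basis of $H^0(W,dH)$ defined over $\Bbbk_0$. We call a section over an extension of $\Bbbk_0$ \emph{generic} if its coordinates are algebraically independent over $\Bbbk_0$. A very general complex section is generic.

Given generic sections over two algebraically closed fields of the cardinality of $\C$, there is a $\Bbbk_0$-isomorphism of the fields taking one section to the other. It therefore suffices to prove the bound for a single generic section, defined over $\C$ or over $\overline{\C(t)}$.

Suppose first that $n\leq d-p$. In Section~\ref{section3} take $c=1$ and $a_1=d$, so that $r=d-n-2\geq p-2$. Proposition~\ref{baseProp}, applied to $Y=D=X$, gives $\mu(X)\geq p$.

Now suppose that $n>d-p$, so that $n\geq2p+2$. Put $c=\lfloor(n+1)/2\rfloor$. Then
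\[
r=3c-n-2\geq n/2-2\geq p-1.
\]
Choose the $G_i$, $A_i$ and $B$ very general, and let $\X\to\A^1$ be the family of Lemma~\ref{familyLemma}. The coordinates of $B$ are algebraically independent over the field generated by $\Bbbk_0$, $t$ and the coordinates of the $G_i$ and $A_i$. So \eqref{familyEq} is a generic section over $\overline{\C(t)}$. It remains to check the two conditions of Proposition~\ref{degenerationProp}.

Let $M\subset\C(Y)$ have index less than $p$. By Proposition~\ref{baseProp} it contains $\C(D)$, so it equals $\C(Y)$ by Theorem~\ref{diagonalThm}(1). Thus $\mu(Y)\geq p$.

By Lemma~\ref{dominationLemma}, the component $X'$ does not dominate $D$, so it does not dominate $Y$. Finally, let $S\times\P^1\dashrightarrow Y$ be dominant and generically finite. The variety $D$ has a nonzero holomorphic form of top degree, so it is not uniruled. The composite map to $D$ is therefore constant on the general fibers over $S$, which means that $\C(D)\subset\C(S)$. By Theorem~\ref{diagonalThm}(2), the map has degree at least $p$.
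\end{proof}

\subsection{Hypersurfaces in projective space}

\begin{corollary}\label{hypersurfaceCor}
A very general hypersurface $X\subset\P^{n+1}$ of degree $d\geq 3$ and dimension $n\geq 1$ satisfies $d/6\leq\mu(X)\leq d-1$. Moreover, $\mu(X)\geq(1/3-o(1))d$ as $d\to\infty$, uniformly in $n$.
\end{corollary}

\begin{proof}
Projection from a general point of $X$ gives the upper bound. The lower bound is trivial for $d\leq12$. For larger $d$, apply Theorem~\ref{mainThm} with the largest prime $p\leq(d-1)/3$. Bertrand's postulate gives $p\geq d/6$, and the prime number theorem gives $p=(1/3-o(1))d$.
\end{proof}

The same lower bounds hold for a very general complete intersection of positive dimension that has an equation of degree $d$. Indeed, we may take $W$ to be the variety defined by the other equations.

A purely transcendental extension of $\C$ of positive transcendence degree has subfields of every finite index. Its finite index subfields can behave very differently.

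\begin{corollary}
For every integer $k$ and all sufficiently large $n$, there is a subfield of finite index in $\C(x_1,\dots,x_n)$ that has no proper subfield of index at most $k$.
\end{corollary}

\begin{proof}
Choose a prime $p>k$ and put $d=3p+1$. Smooth hypersurfaces of degree $d$ and sufficiently large dimension are unirational \cite{HMP98}. The function field of a very general one has the required property by Theorem~\ref{mainThm}.
\end{proof}

\begin{remark}
The component $Y$ itself has a map of degree $p$, so this degeneration cannot give a better bound through Proposition~\ref{degenerationProp}. We leave the following question open.
\begin{itemize}
\item[(Q)] Is there a $d_0$ such that $\mu(X)=d-1$ for very general hypersurfaces of degree $d\geq d_0$ in every dimension?
\end{itemize}
\end{remark}

\end{document}
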